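# The critical Ising interface converges to SLE₃ in the natural parametrization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lawler–Sheffield conjecture for the critical spin Ising model on the square lattice. When each step takes a constant multiple of $\delta^{11/8}$ units of time, the Dobrushin interface converges to SLE₃ parametrized by Minkowski content. The probability that the interface visits $n$ given lattice points is asymptotic to $(c\,\delta^{5/8})^n$ times the $n$-point SLE₃ Green's function. Conditioned to visit one lattice point, the interface converges to two-sided radial SLE₃.

## 1. Introduction

### 1.1 Previous results

Lawler and Sheffield [LS] introduced the natural parametrization of SLE and conjectured that it is the scaling limit of the number of steps of lattice curves. Lawler and Rezaei [LR] identified it with Minkowski content. Field [F] and Zhan [Z] proved that SLE biased by this length is an integral of two-sided radial SLEs. That identity is modelled on lattice curves conditioned to visit a vertex.

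The conjecture is known for loop-erased random walk [LV], using the sharp Green's function estimate of [BLV]. It is also known for triangular site percolation [GPS, HLS], where the pure power normalization comes from [DGLZ]. A recent preprint [FK], which I know only through a citation, concerns random-cluster interfaces, a different family of curves from spin interfaces.

For the spin Ising interface, the best results I know are convergence to SLE₃ *modulo parametrization* [CDHKS] and Wu's estimate $R^{-5/8+o(1)}$ for the two-arm probability [W].

### 1.2 Setting

Spins live on $\mathbb L=(\mathbb Z+\frac12)^2$, at the critical point $e^{-2\beta_c}=\sqrt2-1$. The faces of $\mathbb L$ are centred at the points of $\mathbb Z^2$. A *Dobrushin domain* is the region bounded by a simple cycle of $\mathbb L$ with two marked edges $a,b$. Its boundary spins are $+$ on the clockwise arc from $a$ to $b$ and $-$ on the other arc.

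*Contours* are the paths of $\mathbb Z^2$ that keep $+$ on their left and $-$ on their right, turning left when there is a choice. We draw them shifted by $1/4$ towards the $+$ side. They are then disjoint simple curves, and each edge of $\mathbb L$ is crossed at most once.

The *interface* $\gamma$ is the contour from $a$ to $b$. Let $X_v\in\{0,1,2\}$ be the number of its visits to $v\in\mathbb Z^2$. Write $v\in\gamma$ if $X_v>0$, and put $|\gamma|=\sum_vX_v$.

Let $(\Omega,a,b)$ be a Jordan domain with two distinct boundary points. Let $(\Omega_\delta,a_\delta,b_\delta)$ be Dobrushin domains of mesh $\delta$ whose two boundary arcs converge uniformly to those of $\Omega$. Let $\gamma_\delta$ be their interfaces, and let $\eta$ be chordal SLE₃ in $(\Omega,a,b)$. Put $\alpha=5/8$. The Green's functions and the Minkowski content measure of $\eta$ are

$$G(z_1,\dots,z_n)=\lim_{r_1,\dots,r_n\to0}\ \prod_j r_j^{-\alpha}\;\mathbb P[\operatorname{dist}(z_j,\eta)\le r_j\ \forall j],$$

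$$\mathfrak m(dz)=\lim_{r\to0}r^{-\alpha}\mathbf 1\{\operatorname{dist}(z,\eta)\le r\}\,dA(z)\quad\text{on }\Omega .$$

The natural parametrization is the one with $\mathfrak m(\eta[0,t])=t$.

### 1.3 Results

The constants $c_*,c_\circ\in(0,\infty)$ below do not depend on the domain. We do not compute them.

**Theorem 1.** Assume that the lengths of $\partial\Omega_\delta$ are bounded. Let each step of $\gamma_\delta$ take time $\delta^{11/8}/c_*$, and let $T_\delta$ be the total time. Then $T=\mathfrak m(\Omega)$ is finite. With $\eta$ in its natural parametrization, there is a coupling in which
$$|T_\delta-T|+\sup_{t\ge0}|\gamma_\delta(t\wedge T_\delta)-\eta(t\wedge T)|\to0\quad\text{in probability}.$$
Moreover $\mathbb E|\gamma_\delta|\sim c_*\,\delta^{-11/8}\int_\Omega G\,dA$.

**Theorem 2.** Let $v_j^\delta\in\delta\mathbb Z^2$ converge to distinct points $z_j\in\Omega$.

**(a)** $\mathbb P[v_1^\delta,\dots,v_n^\delta\in\gamma_\delta]=(c_\circ\delta^{5/8})^n\,\big(G(z_1,\dots,z_n)+o(1)\big)$.

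**(b)** Conditioned on $v_1^\delta\in\gamma_\delta$, the curve $\gamma_\delta$ converges in law, modulo parametrization, to two-sided radial SLE₃ through $z_1$.

**(c)** In the full plane, the probability that a contour crosses a square annulus of radii $1\le r<R$ is comparable to $(r/R)^{5/8}$.

The proof has two parts. Sections 2–3 show that the interface, conditioned to approach a point, forgets its surroundings at a power rate. Section 4 proves a power rate of convergence to SLE₃ in a square. Its main step is a correlation inequality that replaces the rough tip of the interface by a wired arc, for which sharp estimates are available. Section 5 combines the two parts to obtain the pure power.

Arm separation goes back to Kesten [K]. The use of ratio limits and second moments comes from [GPS], and combining ratio limits with a convergence rate comes from [DGLZ]. The weighted contraction in Section 3 is adapted from [HM].

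### 1.4 Results used

We use the FKG inequality, the Edwards–Sokal coupling, the switching lemma [GHS], and standard Beurling and Loewner estimates. Facts about Smirnov's observable are stated in Section 4. The other inputs are as follows.

**(I1)** [DHN] In the critical FK-Ising model, primal and dual crossings of rectangles of bounded aspect ratio have probability bounded below, uniformly in size and boundary conditions.

**(I2)** [CDHKS] $\gamma_\delta\to\eta$ in law, for the uniform distance modulo parametrization.

**(I3)** [LR, RZ] The limits defining $G$ exist. The limit defining $\mathfrak m$ holds almost surely and in $L^1$ against functions in $C_c(\Omega)$. The measure $\mathfrak m$ has no atoms and charges every subarc of $\eta$. For $\rho=\operatorname{dist}(z,\partial\Omega)\ge2r$,
$$\mathbb P[\operatorname{dist}(z,\eta)\le r]=G(z)\,r^\alpha\big(1+O((r/\rho)^c)\big).$$
The function $G(z)$ is conformally covariant with exponent $\alpha$, and is a constant times $(\operatorname{Im}z)^{-\alpha}\sin^{5/3}(\arg z)$ in $(\mathbb H,0,\infty)$.

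**(I4)** Let $\mathbb E^z$ denote two-sided radial SLE₃ through $z$. Its law is weakly continuous in $z$, by the comparison and escape estimates of [F, §4]. By [Z, Corollary 4.3], for bounded $\Phi$ and $\varphi\in C_c(\Omega)$,
$$\mathbb E[\mathfrak m(\varphi)\Phi(\eta)]=\int\varphi(z)G(z)\,\mathbb E^z[\Phi]\,dA(z).$$

Positive constants and exponents $c,C$ may change from line to line.

## 2. Crossing lemmas

In Sections 2–3 the mesh is $1$. Put $\Lambda_R=[-R-\frac12,R+\frac12]^2$, rounding $R$ down if necessary. The spins *outside* $\Lambda_R$ include those on $\partial\Lambda_R$. Let $\mu$ be the full-plane measure.

**Lemma 3 (mixing).** Given any spins outside $\Lambda_{2R}$, the law of the spins in $\Lambda_R$ has density between $c$ and $C$ with respect to their law under $\mu$.

*Proof.* Let $Z(\zeta,\zeta')$ be the partition function of the annulus with inner boundary spins $\zeta$ and outer boundary spins $\zeta'$. By FKG, $\log Z$ is supermodular, so
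$$1\le\frac{Z(\zeta,\zeta')Z(-,-)}{Z(\zeta,-)Z(-,\zeta')}\le\frac{Z(+,+)^2}{Z(+,-)^2}.$$
The ratio $Z(+,-)/Z(+,+)$ is the wired FK probability that no open path crosses the annulus. It is at least $c$ by (I1). Thus $Z$ factorizes up to bounded factors, which proves the claim. ∎

Let $\ell$ be a connected union of at most $K$ segments, of total length at most $Ks$, where $s$ is large. Let $N(\ell)$ be its open $s$-neighbourhood. A *copy* of $\ell$ is a continuous map from $\ell$ to the graph $\mathbb L$ that moves points by at most $s/2$.

**Lemma 4 (barriers).** Suppose $N(\ell)$ lies in the domain. Let $\Gamma$ be a finite union of oriented contour pieces. Let $V$ be a union of components of $N(\ell)\setminus\Gamma$ that touches $\Gamma$ only from the left, or only from the right. Condition on $\Gamma$ being present and on any spins outside $V$. Then there is an event of probability at least $c(K)$, determined by the spins in $V$, on which some copy of $\ell$ meets no contour inside $V$.

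*Proof.* Say $V$ is on the left; the other case exchanges the signs. The presence of $\Gamma$ prescribes certain adjacent spins, $+$ on the left and $-$ on the right. These include both ends of each edge that $\Gamma$ crosses.

Let $N'$ be the set of sites within $3s/4$ of $\ell$, and let $S$ be the set of unprescribed sites of $N'\cap V$. A neighbour of $S$ in $N'\setminus S$ lies in $V$ and is prescribed, so it is $+$. Hence the spins on $S$, completed by $+$ on $N'\setminus S$, dominate the Ising model on $N'$ with $-$ boundary conditions.

In that model, a rectangle of size $s/50\times s/100$ within $s/2$ of $\ell$ has a lengthwise nearest-neighbour $+$ crossing with probability at least $c$. Indeed, (I1) gives an open crossing surrounded by a dual circuit, and its cluster is $+$ with probability $1/2$.

By FKG, the completed configuration therefore contains a $+$ copy of $\ell$ with probability at least $c(K)$. An edge of this copy that meets $V$ is either crossed by $\Gamma$, or has two $+$ ends in $V$. In neither case does a contour cross it inside $V$. ∎

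An *arc of $\Lambda_R$* is a component of the intersection of a contour with $\Lambda_R$ that has its ends on $\partial\Lambda_R$. Two points of $\partial\Lambda_R$ are *$\varepsilon$-separated* if both boundary intervals between them have length at least $\varepsilon R$. An arc is $\varepsilon$-separated if its ends are. In the next two lemmas, $0<\varepsilon\le1$ and $R\ge R_0(\varepsilon)$.

**Lemma 5 (closing).**

**(a)** Under $\mu$, condition on the presence of an arc $\omega$ of $\Lambda_R$ that is not $\varepsilon$-separated. Its contour reaches $\partial\Lambda_{3R}$ with probability at most $C\varepsilon^c$.

**(b)** In a Dobrushin domain containing $\Lambda_{9R}$, condition on the spins outside $\Lambda_{9R}$. Condition also on the parts $\gamma^a,\gamma^b$ of $\gamma$ before its first and after its last visit to $\Lambda_{6R}$. If their tips are not $\varepsilon$-separated, then $\gamma$ meets $\Lambda_R$ with probability at most $C\varepsilon^c$.

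*Proof.* Let $J$ be the short boundary interval between the two ends. In (a), put $\Gamma=\omega$ and let $O$ be the exterior of the Jordan curve $\Gamma\cup J$. In (b), put $\Gamma=\gamma^a\cup\gamma^b$ and let $O$ be the side of the crosscut $\Gamma\cup J$ containing $0$.

In both cases $O$ touches $\Gamma$ from one side only. The event in question requires a contour path in $O$ from $J$ to distance $2R$ from $J$. Take $c\log(1/\varepsilon)-C$ concentric squares around $J$, with geometrically increasing radii at most $R$ and disjoint neighbourhoods. By Lemma 4 with $V=N(\ell)\cap O$, each square blocks every such path with conditional probability at least $c$. ∎

**Lemma 6 (extension).** Under $\mu$, condition on the presence of an arc $\omega$ of $\Lambda_R$ that meets $\Lambda_{R/3}$.

**(a)** With probability at least $c$, no other arc of $\Lambda_R$ meets $\Lambda_{R/3}$.

**(b)** If $\omega$ is $\varepsilon$-separated, then with probability at least $c(\varepsilon)$ the event in (a) holds and $\omega$ lies in a $1$-separated arc of $\Lambda_{3R}$.

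*Proof.* Let $U_\pm$ be the left and right components of $\Lambda_R\setminus\omega$, and put $I_\pm=U_\pm\cap\partial\Lambda_R$.

For (a), apply Lemma 4 to $\ell=\partial\Lambda_{R/2}$ with $s=R/10$, once in $U_+$ and once in $U_-$. Any other arc lies in $U_+$ or $U_-$, so it is blocked.

For (b), take $s=c\varepsilon R$ with $c$ small. Let $\ell_\pm$ consist of the square at depth $10s$ inside $\partial\Lambda_R$, together with two legs that leave $\Lambda_R$ through $I_\pm$. Route the four legs at mutual distance at least $10s$, so that they cross $\partial\Lambda_{3R}$ at the midpoints of its four sides. Arrange that $N(\ell_\pm)\cap\partial\Lambda_R\subset I_\pm$.

The sets $V_\pm=N(\ell_\pm)\cap(U_\pm\cup\Lambda_R^c)$ are disjoint from each other and from the sets used in (a). So we may apply Lemma 4 to each in turn. Every copy of the square meets $\omega$. Following each leg inward, and then the square, until it first meets $\omega$ gives four contour-free paths. Two arrive on the left of $\omega$ and two on the right.

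The contour of $\omega$ therefore cannot close up inside $\Lambda_{3R}$. The ends of its arc in $\Lambda_{3R}$ separate two of the legs from the other two, so that arc is $1$-separated. ∎

## 3. A ratio limit theorem

### 3.1 States

Fix a Dobrushin domain containing $\Lambda_R$, and spins outside $\Lambda_R$ for which $\gamma$ reaches $\Lambda_R$. The *state at scale $R$* records two things:

- the spins on $\partial\Lambda_R$;
- the way outside contours pair the points where contours cross $\partial\Lambda_R$.

Two points are left unpaired, and they lead to $a$ and $b$. The state $\xi$ determines the conditional law of $\gamma\cap\Lambda_R$. There are finitely many states at each scale. Define
$$h^r(\xi)=\mathbb P_\xi[\gamma\text{ meets }\Lambda_r],\qquad h=h^0,\qquad m(R)=\max_{\xi\text{ at scale }R}h(\xi).$$
The function $m$ is nonincreasing. Let $T_R$ be the transition kernel from states at scale $9R$ to states at scale $R$, killed if $\gamma$ misses $\Lambda_R$.

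Let $E_R$ be the event that exactly one arc of $\Lambda_{3R}$ meets $\Lambda_R$, and that this arc is $1$-separated. Equivalently, exactly two contour strands cross the annulus between the two boxes, and their outer ends are $1$-separated. So $E_R$ depends only on the spins in the closed annulus.

On $E_R$, the contours in the annulus pair all but two of the crossing points of $\partial\Lambda_R$. This defines a state $\hat\xi$, which is the actual state whenever $\gamma$ meets $\Lambda_R$. Put $\nu_R=\mu[E_R,\ \hat\xi\in\cdot\,]$.

**Lemma 7 (minorization).** For $t>0$ and $R\ge R_0(t)$, every state $\xi$ at scale $9R$ with $T_R1(\xi)\ge t$ satisfies
$$\mathbb P_\xi[E_R,\ \gamma\text{ meets }\Lambda_R,\ \hat\xi\in\cdot\,]\ge c(t)\,\nu_R .$$

*Proof.* By Lemma 5(b) there is $\varepsilon=\varepsilon(t)$ such that, with probability at least $t/2$, the pieces $\gamma^a,\gamma^b$ exist and have $\varepsilon$-separated tips. Condition on them.

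Reveal the spins in $\Lambda_R$, and the union $\Gamma$ of all arcs and loops in $\Lambda_{3R}$ that meet $\Lambda_R$. By Lemma 3, the law of these data is at least $c$ times their law under $\mu$. They determine $E_R$ and $\hat\xi$. It remains to show that, on $E_R$, the interface meets $\Lambda_R$ with conditional probability at least $c(\varepsilon)$.

Colour the components of $\Lambda_{3R}\setminus\Gamma$ alternately, in agreement with the spins in $\Lambda_R$. Every curve of $\Gamma$ meets $\Lambda_R$, so it has colour $+$ on its left. Thus each component touches $\Gamma$ from one side only. On $E_R$, exactly two components $U_\pm$ meet $\partial\Lambda_{3R}$, in intervals $I_\pm$. Likewise $\gamma^a\cup\gamma^b$ splits the part of the domain outside $\Lambda_{6R}$ into left and right parts $U'_\pm$. These meet $\partial\Lambda_{6R}$ in intervals $I'_\pm$.

Let $\ell_\pm$ consist of a square just inside $\partial\Lambda_{3R}$, a square just outside $\partial\Lambda_{6R}$, and a leg joining them through $I_\pm$ and $I'_\pm$. Space them as in Lemma 6. Apply Lemma 4 to the part of $N(\ell_\pm)$ lying in $U_\pm$, in $U'_\pm$, or between the two boxes. These two sets are disjoint.

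With probability at least $c(\varepsilon)$ we obtain contour-free paths from $\Gamma$ to both the left side and the right side of $\gamma^a\cup\gamma^b$. If $\gamma$ missed $\Lambda_R$, the connected set $\Lambda_R\cup\Gamma$ would lie on one side of $\gamma$. The two paths exclude this. ∎

Let $n_r(R)$ be the $\mu$-expected number of arcs of $\Lambda_R$ that meet $\Lambda_r$.

**Lemma 8.** For all large $R$ that are powers of $3$, and all $r\le R/3$,
$$n_r(R)\le C\nu_R(h^r),\qquad \nu_R(h)\ge c_0\,m(R),\qquad m(9R)\ge c_0\,m(R).$$

*Proof.* Let $n_r^\varepsilon$ count only the $\varepsilon$-separated arcs. Summing Lemmas 5(a) and 6(b) over arcs gives
$$n_r(3R)\le C\varepsilon^c n_r(R)+n_r^\varepsilon(R),\qquad n_r^\varepsilon(R)\le C(\varepsilon)\,n_r^1(3R).\tag{1}$$
In the second sum the events are disjoint, by the uniqueness in Lemma 6.

Put $q(R)=n_r(R)/n_r^1(R)$. Using the second inequality also with $\varepsilon=1$, and then fixing $\varepsilon$ small, we get $q(3R)\le q(R)/2+C$.

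At the first admissible scale, $n_r\le C$ by Lemma 6(a). At that scale we also have $n_r^1\ge c$. For large $r$, force horizontal $+$ and $-$ crossings near heights $\pm r/2$, as in the proof of Lemma 4; an arc then runs between them. Bounded $r$ gives finitely many cases. Hence $q$ is bounded, uniformly in $r$.

By (1) and Lemma 6(a),
$$n_r(R)\le Cn_r^1(3R)\le C\mu[E_R,\text{ its arc meets }\Lambda_r]=C\nu_R(h^r).$$
Lemma 3 gives $m(R)\le Cn_0(R/3)\le Cn_0^1(R)$, which proves the second claim. By (I2), the Dobrushin square $\Lambda_{9R}$ marked at opposite midpoints is a state with $T_R1\ge c$. Lemma 7 now gives the third claim. ∎

### 3.2 Contraction

Let $\mathcal G_R$ be generated by the spins outside $\Lambda_R$. Call $\Phi$ an *exterior functional* of $\Lambda_R$ if it is a function of these spins and of the ordered list of pieces of $\gamma$ outside $\Lambda_R$. It need not be $\mathcal G_R$-measurable.

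**Proposition 9.** Let $r\ge1$. Let $F$ be a function of $\gamma\cap\Lambda_r$ with $|F|\le1$ and $F(\emptyset)=0$. There is a number $\lambda(F)$, with $|\lambda(F)|\le C/m(r)$, such that
$$\Big|\mathbb E\big[(F-\lambda(F)\mathbf 1_{0\in\gamma})\,\Phi\mid\mathcal G_R\big]\Big|\le C\Big(\frac rR\Big)^c\frac{m(R)}{m(r)}.\tag{2}$$
This holds for every $R\ge r$, every Dobrushin domain containing $\Lambda_R$, and every exterior functional $\Phi$ of $\Lambda_R$ with $|\Phi|\le1$.

*Proof.* By Lemma 8 we may assume that $r$ and $R$ are large powers of $9$.

*Step 1: one scale.* Consider the kernel $T=T_S$, and write $\nu=\nu_S$, $m=m(S)$, $m'=m(9S)$ and $h'=Th$. If $T1(\xi)\ge c_0/4$, then Lemmas 7 and 8 give $h'(\xi)\ge cm$. So there is a constant $K$ such that, at all states,
$$m\,T1\le m'/4+Kh'.$$
For a small constant $\beta>0$, put $w=h+\beta m$ and $w'=h'+\beta m'$. Then
$$Tw\le(1+\beta K)h'+\beta m'/4 .\tag{3}$$

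Call $\xi$ *good* if $h'(\xi)\ge m'/(16K)$. A good state has $T1(\xi)\ge c_0/(16K)$. Put $p=2\beta K$. Since $h'\le m\le\nu(h)/c_0$, Lemma 7 shows that for $\beta$ small enough,
$$T(\xi,\cdot)\ge p\,h'(\xi)\,\nu/\nu(h)\quad\text{at good states}.\tag{4}$$

Suppose $|f|\le w$, and set $\lambda=p\,\nu(f)/\nu(h)$. Then $|\lambda|\le2p$ if $\beta\le c_0$. At good states, (3) and (4) give
$$|Tf-\lambda h'|\le Tw-ph'\le(1-\beta K)h'+\beta m'/4.$$
At the other states,
$$|Tf-\lambda h'|\le(1+5\beta K)h'+\beta m'/4\le(1-\beta K)h'+\tfrac58\beta m'.$$
So $|Tf-\lambda h'|\le\theta w'$ everywhere, where $\theta=\max(1-\beta K,\frac58)<1$.

Let $T^\circ$ be the kernel that is also killed on $E_S$. The minorization (4) holds for $T-T^\circ$. The same two estimates therefore give $T^\circ w\le\theta w'$.

*Step 2: iteration.* Start from $f(\xi)=\mathbb E_\xi F$ at scale $r$, so that $|f|\le w/(\beta m(r))$. Apply Step 1 repeatedly to the remainder. The multiples of $h$ that are subtracted have coefficients $O(\theta^k/m(r))$. Let $\lambda(F)$ be their sum. This proves (2) for $\Phi=1$. In particular, for states $\xi$ at scale $R\geq S$,
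$$h^S(\xi)\le Cm(R)/m(S).\tag{5}$$

Let $E$ be the union of the events $E_{9^i}$ with $S\le9^i<R$. Iterating $T^\circ w\le\theta w'$ gives
$$\mathbb P_\xi[\gamma\text{ meets }\Lambda_S,\ E^c]\le C(S/R)^c\,m(R)/m(S).\tag{6}$$

*Step 3: general $\Phi$.* Take a power of nine $S\asymp\sqrt{rR}$ and condition on $\mathcal G_S$. Only configurations in which $\gamma$ meets $\Lambda_S$ contribute.

On $E$, the interface stays inside $\Lambda_R$ between its first and last visits to $\Lambda_S$. So $\Phi$ is determined by $\mathcal G_S$ there. By (5) and the case $\Phi=1$, this part contributes at most
$$C\,\frac{m(R)}{m(S)}\Big(\frac rS\Big)^c\frac{m(S)}{m(r)}.$$
On $E^c$, use (6) together with $\mathbb E[\,|F|+|\lambda(F)|\mathbf 1_{0\in\gamma}\mid\mathcal G_S]\le Cm(S)/m(r)$. ∎

Let $\lambda_r=\lambda(\mathbf 1\{\operatorname{dist}(0,\gamma)\le r\})$. Let $\mathcal A(r,R)$ be the event that a contour joins $\Lambda_r$ to $\partial\Lambda_R$. We claim that
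$$1\le\lambda(X_0)\le2,\qquad\lambda_r\asymp\frac1{m(r)},\qquad\mu[\mathcal A(r,R)]\asymp\frac{m(R)}{m(r)}.\tag{7}$$
Indeed, $\lambda(F)=\lim_{R\to\infty}\mathbb E_\xi F/h(\xi)$ along states that maximize $h$, which gives the first claim. The remaining lower bounds follow from $h\le m(r)h^r$, Lemma 3 and Lemma 8. The upper bound for $\mathcal A$ follows from Lemma 8 and (5).

## 4. A power rate of convergence in the square

Take the domain $\Lambda_N$, marked at its bottom and top middle edges. Rescale it by $\delta=1/(N+\frac12)$ to $Q=(-1,1)^2$. Let $\phi:Q\to\mathbb H$ be the conformal map sending $-i,\pm1,i$ to $0,\pm1,\infty$. Let $g_t$ and $W_t$ be the Loewner maps and driving function of $\phi(\gamma)$. In Sections 4.1–4.3 we follow $\gamma$ only while it stays within $1/10$ of $-i$.

### 4.1 Two martingales

Let $\mathsf G_0$ be the graph $\delta\mathbb Z^2\cap Q$. Let $v_0,x_\pm,x_0$ be its vertices nearest to $-i,\pm1,i$. The unshifted contours form an edge set whose odd vertices are $v_0$ and $x_0$, with weight $\sqrt2-1$ per edge.

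At each vertex, the interface examines the left, straight and right edges in that order, until it finds one that is present. Let $\mathsf G_n$ be the graph of edges not examined in the first $n$ steps, and let $v_n$ be the current vertex. The remaining configuration is an arbitrary edge set of $\mathsf G_n$ with odd vertices $v_n$ and $x_0$.

Write $\langle\cdot\rangle$ for correlations of the free critical Ising model on a graph. By the high-temperature expansion,
$$M_n^\pm=\frac{\langle\sigma_{v_n}\sigma_{x_\pm}\rangle_{\mathsf G_n}}{\langle\sigma_{v_n}\sigma_{x_0}\rangle_{\mathsf G_n}}$$
is a constant times the likelihood ratio of the first $n$ steps for the targets $x_\pm$ and $x_0$. Hence $M^\pm$ are martingales.

**Proposition 10.** Let $t$ be the capacity time after $n$ steps. There are constants $C_\pm>0$ such that, uniformly over the explored path,
$$M_n^\pm=C_\pm\frac{\sqrt{g_t'(\pm1)}}{|g_t(\pm1)-W_t|}\,\big(1+O(\delta^c)\big).$$

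### 4.2 Proof of Proposition 10

*Step 1: geometry.* Let $D$ be $Q$ minus the explored curve, and let $\psi:D\to\mathbb D$ be conformal with $\psi(0)=0$. By Beurling's estimate, $\psi$ sends connected sets of diameter $s$ to sets of diameter $O(\sqrt s)$.

The shifted curve avoids $\mathsf G_n$. It crosses, or runs alongside, every examined edge. So all examined edges lie in the outer face of $\mathsf G_n$. Therefore the 2-connected component $\mathsf B$ of $\mathsf G_n$ containing $x_0,x_\pm$ is the full lattice graph enclosed by a simple cycle.

The vertex $v_n$ is attached to $\mathsf B$ through a single boundary vertex $v$, possibly $v_n$ itself. Correlations factor at $v$, so
$$M_n^\pm=\langle\sigma_v\sigma_{x_\pm}\rangle_{\mathsf B}\big/\langle\sigma_v\sigma_{x_0}\rangle_{\mathsf B}.$$

The lattice square on the outer side of a boundary edge of $\mathsf B$ either meets $\partial Q$ or has an examined edge. So the midpoint of each boundary edge is joined to $\partial D$ by a path of length $O(\delta)$ that avoids $\mathsf G_n$. Choose these paths noncrossing, merging them when they meet. They divide the region between $\partial\mathsf B$ and $\partial D$ into cells. Each cell is cut off by a crosscut of diameter $O(\delta)$, so its $\psi$-image has diameter $O(\sqrt\delta)$.

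Thus, up to errors $O(\sqrt\delta)$, the map $\psi$ sends $\partial\mathsf B$ to the unit circle in cyclic order, and sends $v$ to the image of the tip.

*Step 2: replacing the tip by a wired arc.* For a boundary arc $I$ of $\mathsf B$, let $P^I_x$ be the probability that $x$ is connected to $I$ in the FK-Ising model wired on $I$ and free elsewhere. Suppose $I$ starts at $v$, and $I,x,y$ occur in this order around $\partial\mathsf B$, in either direction. We claim that
$$\frac{P^I_x}{P^I_y}\ge\frac{\langle\sigma_v\sigma_x\rangle_{\mathsf B}}{\langle\sigma_v\sigma_y\rangle_{\mathsf B}}.\tag{8}$$

Expanding $\prod_{u\in I}(1+\sigma_u)$ shows that $P_x^I$ is proportional to $\sum_A\langle\sigma_A\sigma_x\rangle$, summed over $A\subset I$ of odd size. So it suffices to prove
$$\langle\sigma_A\sigma_x\rangle\langle\sigma_v\sigma_y\rangle\ge\langle\sigma_A\sigma_y\rangle\langle\sigma_v\sigma_x\rangle.$$
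By the switching lemma, both sides are sums over pairs of currents with sources $A\triangle\{v,x,y\}$ and $\emptyset$. The left sum is restricted to $v\leftrightarrow y$, and the right sum to $v\leftrightarrow x$.

The source $y$ is connected to another source, which lies in $A\cup\{v,x\}$. By planarity, such a connection meets every path from $v$ to $x$. So $v\leftrightarrow x$ implies $v\leftrightarrow y$, and (8) follows.

*Step 3: Smirnov's observable.* Put $\tau=2(\sqrt2-1)$. Define two random walks, each jumping at rate $1$ to its neighbours.

- The first walks on the vertices of $\mathsf B$. It is absorbed on $I$ with value $1$. It is also absorbed with value $0$, at rate $\tau$ for each missing lattice edge at its position.
- The second walks on the inner faces of $\mathsf B$. It is absorbed across each edge of $I$ at rate $\tau$ with value $1$, and across each other boundary edge at rate $1$ with value $0$.

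Let $h_\bullet$ and $h_\circ$ be the expected absorption values.

We use the following facts [S; CS, §3.6; DHN, §§2.2, 3.1]. The observable assigns a real number $f$, up to sign, to each corner, meaning an incident vertex–face pair. With suitable signs, three consecutive corners around an edge satisfy $f_0+f_2=\sqrt2f_1$. At an outer corner of a vertex $x$ on the free arc, $|f|=P_x^I$. There is a function $H$ with $H(\text{vertex})-H(\text{face})=f^2$, equal to $1$ on $I$ and to $0$ on the outer faces along the free arc. It satisfies $H\le h_\bullet$ on vertices and $H\ge h_\circ$ on inner faces.

The value of $\tau$ matters below, so we recall its origin. Around a vertex $x$ with corner values $f_1,\dots,f_4$ and $f_5=-f_1$, the increments of $H$ along the edges are $f_k^2+f_{k+1}^2-2\sqrt2f_kf_{k+1}$. These four expressions have nonnegative sum. At a missing edge $f_k=f_{k+1}$, and the expression equals $-\tau H(x)$.

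Now let $xx'$ be a free boundary edge on a flat side, and let $x^*$ be its inner face. Write $f_1,f_2$ for the values at its two outer corners. Then
$$H(x^*)=f_1^2-(\sqrt2f_1-f_2)^2\le\tau|f_1f_2|.$$
Consequently
$$(P_x^I)^2\le h_\bullet(x),\qquad(P_{x'}^I)^2\le h_\bullet(x'),\qquad P_x^IP_{x'}^I\ge h_\circ(x^*)/\tau.\tag{9}$$

*Step 4: the bounds in (9) match.* Let $I$ correspond, as in Step 1, to a short circle arc $J$ ending at the image of the tip. Let $u$ be the harmonic measure of $J$, pulled back to $D$. Let $u^\pm$ be the same function for $J$ enlarged or shrunk by $\delta^{1/32}$ at each end.

Start either walk within $\delta^{1/4}$ of $\partial D$. From the boundary of $\mathsf B$ it is absorbed in a bounded number of steps with probability at least $c$. The weak Beurling estimate therefore shows that it is absorbed before moving distance $\delta^{1/8}$, with probability $1-O(\delta^c)$. In that case its $\psi$-image moves by $O(\delta^{1/16})$. At such starting points,
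$$u^--C\delta^c\le h_\bullet,\,h_\circ\le u^++C\delta^c .$$

Farther from $\partial D$, Taylor's formula bounds the one-step drift of $u^\pm$ by $C\delta^4(\delta^{1/4})^{-4}=C\delta^3$. The expected number of steps is $O(\delta^{-2})$. So the same inequalities hold everywhere. Hence $h_\bullet$ and $h_\circ$ equal $u+O(\delta^{2c_1})$ in fixed neighbourhoods of $\pm1$ and $i$, for a small absolute constant $c_1>0$.

Let $x\in\{x_0,x_\pm\}$. Let $u'(x)$ be the inward normal derivative of $u$ at the corresponding side midpoint, and let $y$ denote distance to that side. Near $x$, the functions $y+\delta(1/\tau-1/2)$ and $y$ are exactly harmonic for the first and second absorbed walk respectively.

In the half-box of size $\delta^{c_1}$ around $x$, the functions $h_\bullet,h_\circ$ differ from $u'(x)$ times these linear functions by $O(\delta^{2c_1})$. From $x$, $x'$ or $x^*$, the walk leaves the half-box before absorption with probability $O(\delta^{1-c_1})$. Thus $\tau h_\bullet(x)$, $\tau h_\bullet(x')$ and $h_\circ(x^*)$ all equal $\delta\,(u'(x)+O(\delta^{c_1}))$.

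Choose $|J|\asymp\delta^{c_1/2}$. Since $u'(x)\asymp|J|$, (9) gives
$$(P_x^I)^2=\tau^{-1}\delta\,u'(x)\big(1+O(\delta^{c_1/2})\big).$$
The half-plane Poisson kernel gives
$$\frac{u'(x_\pm)}{u'(x_0)}=C_\pm^2\,\frac{g_t'(\pm1)}{(g_t(\pm1)-W_t)^2}\,\big(1+O(|J|)\big).$$
Apply (8) with $I$ on each side of $v$ in turn. This gives matching upper and lower bounds for $M_n^\pm$. ∎

### 4.3 The driving function

The next argument follows [LSW, BJK].

**Lemma 11.** There are a stopping time $T\le1$ with $\sqrt T+|W_T|\ge c$, and a coupling with a standard Brownian motion $B$, such that $\sup_{t\le T}|W_t-B_{3t}|\le\delta^c$ with probability $1-O(\delta^c)$.

*Proof.* Let $\epsilon$ be a small power of $\delta$, chosen so that the error in Proposition 10 is $O(\epsilon^3)$. One lattice step changes $t$ by $O(\delta)$ and $W$ by $O(\sqrt\delta)$.

Group the steps into blocks, ending a block when $\Delta t\ge\epsilon^2$ or $|\Delta W|\ge\epsilon$. Let $t_k$ be the block end times. Let $T$ be the first of them at which $\sqrt t+|W_t|$ exceeds a small constant. Choose this constant so that the curve is still within $1/10$ of $-i$.

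Put $Z_\pm=g_t(\pm1)-W_t$. By Proposition 10 and Loewner's equation, over one block
$$\frac{\Delta M^\pm}{M^\pm}=\frac{\Delta W}{Z_\pm}+\frac{(\Delta W)^2-3\Delta t}{Z_\pm^2}+O(\epsilon^3).$$
Here $Z_+\asymp1$ and $-Z_-\asymp1$. The two martingale identities therefore show that $\Delta W$ and $(\Delta W)^2-3\Delta t$ both have conditional mean $O(\epsilon^3)$.

Let $K=\lceil\epsilon^{-9/4}\rceil$. The sum of $(\Delta W)^2+\Delta t$ over the first $K$ blocks before $T$ has bounded expectation. Each block contributes at least $\epsilon^2$. So $T$ occurs within $K$ blocks with probability $1-O(\epsilon^{1/4})$.

Embed the centred increments of $W$ in $B$ by Skorokhod's method, at times $s_k$. Then $|W_{t_k}-B_{s_k}|\le CK\epsilon^3$. The increments of $s_k-3t_k$ have conditional mean $O(\epsilon^3)$ and second moment $O(\epsilon^4)$. By Doob's inequality, $\max_{k\le K}|s_k-3t_k|$ has $L^2$ norm $O(\epsilon^{3/4})$. The Brownian modulus of continuity completes the proof. ∎

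### 4.4 Hitting probabilities

Fix a sufficiently small $\varepsilon_0>0$. Let $z\in\delta\mathbb Z^2$ lie on the imaginary axis, at distance $\rho=\delta^{\varepsilon_0}+O(\delta)$ from $-i$. Let $\eta$ be SLE₃ in $(Q,-i,i)$. By (I3), $G(z)\asymp\rho^{-\alpha}$.

**Proposition 12.** There is $c_2\in(0,1)$ such that, uniformly for $r\le\rho/4$,
$$\mathbb P[\operatorname{dist}(z,\gamma)\le r]=G(z)\,r^\alpha\big(1+O((r/\rho)^c)\big)+O(\rho^{c_2}).$$

*Proof.* Couple the curves by Lemma 11, and let $\epsilon=\delta^c$ be the bound on the difference of the driving functions. When the coupling succeeds, both curves have left a half-box of fixed size around $-i$ by time $T$.

*Step 1: late returns are unlikely.* Stop $\gamma$ when it leaves that half-box, which it splits into a left part and a right part. Apply Lemma 4 in each part to $c\log(1/\rho)$ concentric squares around $-i$. The proof of that lemma still applies, because the boundary spins adjacent to the left part are $+$, and those adjacent to the right part are $-$. So $\gamma$ later returns to the disc $B(-i,3\rho)$ with probability $O(\rho^c)$. By (I2), the same bound holds for $\eta$.

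*Step 2: the point $z$ is not nearly enclosed.* Let $y_t(w)=\operatorname{Im}g_t(\phi(w))$, and let $\tilde y_t(w)$ be the same quantity for $\eta$. We claim that
$$\mathbb P[\tilde y_1(z)<\rho^{12}]\le C\rho^c.\tag{10}$$

Write $y_0=\tilde y_0(z)\asymp\rho$. In the standard time change [Z, Appendix A],
$$\tilde y=y_0e^{-2s},\qquad t=y_0^2\int_0^se^{-4u}\cosh^2V_u\,du,\qquad dV=\sqrt3\,d\hat B+\tfrac52\tanh V\,ds.$$
Define $\chi$ by $\chi(0)=0$ and $\chi'(x)=\frac53\cosh^{-5/3}(x)\int_0^x\cosh^{5/3}(u)\,du$. Then $\chi'(x)\to\pm1$ as $x\to\pm\infty$. Also $\chi(V_s)-\frac52s$ is a martingale with bounded diffusion coefficient.

Hence $|V_s|\ge\frac94s$ on $[S,S+1]$ with probability $1-O(e^{-cS})$. Take $e^{-S}=y_0^5$. On this event, the capacity time at $s=S+1$ is at least $cy_0^2e^{S/2}\ge1$. So $\tilde y_1(z)\ge e^{-2}y_0^{11}$, which proves (10).

*Step 3: comparing the curves.* Fix $w$ with $y_0(w)\le1$. Let $\Delta_t$ be the difference of the two Loewner flows started at $\phi(w)$, and let $Z_t,\tilde Z_t$ be the centred flows. Then
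$$|\partial_t\Delta_t|\le\frac{2(|\Delta_t|+\epsilon)}{|Z_t||\tilde Z_t|},\qquad\int_0^t\frac{2\,du}{|Z_u|^2}=\log\frac{y_0}{y_t},$$
and likewise for $\tilde Z$. Gronwall's inequality gives $|\Delta_t|\le\epsilon/\sqrt{y_t\tilde y_t}$. It follows that
$$y_T(w)\ge y\ \text{ and }\ \epsilon\le y^2/4\quad\Longrightarrow\quad\tilde y_T(w)\ge y/2.\tag{11}$$
Indeed, at a first time with $\tilde y_t=y/2$ we would have $|\Delta_t|<y/2$, a contradiction. The same implication holds with the curves exchanged.

Choose $\varepsilon_0$ so small that $\epsilon\le\rho^{27}$. By (10) and (11), both $y_T(z)$ and $\tilde y_T(z)$ are at least $\rho^{12}/2$, with probability $1-O(\rho^c)$.

On this event, suppose one curve avoids $B(z,r)$ up to time $T$, where $r\le\rho/2$. By Harnack's inequality, its function $y_T$ is at least $\rho^{13}/4$ on $B(z,(1-\rho)r)$. By (11), the other curve avoids this smaller disc up to time $T$.

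With Step 1, this places $\mathbb P[\operatorname{dist}(z,\gamma)\le r]$ between the SLE probabilities for the radii $(1\pm2\rho)r$, up to $O(\rho^c)$. Now apply (I3). ∎

## 5. The pure power

**Proposition 13.** There is $A\in(0,\infty)$ such that $\lambda_r=A\,r^\alpha(1+O(r^{-c}))$.

*Proof.* Use the square and the point $z$ of Section 4.4, now in lattice units. Put $R=\rho/\delta$ and $p(r)=\mathbb P[\operatorname{dist}(z,\gamma)\le r]$.

Take a power of three $R'$ comparable to a sufficiently small fixed multiple of $R$. By Proposition 12, $\gamma$ meets $z+\Lambda_{R'}$ with probability at least $c$. So with probability at least $c/2$, its state at scale $9R'$ around $z$ has $T_{R'}1\ge c/2$. Lemmas 7 and 8 then give $\mathbb P[z\in\gamma]\ge c\,m(R)$. Hence, by (2) and (7),
$$p(r)=\lambda_r\,\mathbb P[z\in\gamma]\,\big(1+O((r/R)^c)\big).$$

Let $r_N=R\rho^{c_2}$, which is asymptotic to a positive power of $N$. For $r\in[r_N,4r_N]$, the main term in Proposition 12 has order $\rho^{\alpha c_2}$. So all relative errors are $O(N^{-c})$. Dividing the two formulas for $p$ at two such radii gives
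$$\frac{\lambda_{r'}}{\lambda_r}=\Big(\frac{r'}r\Big)^\alpha\big(1+O(r^{-c})\big),\qquad r\le r'\le2r.$$
This holds for all large $r$, since we may choose $N$ according to $r$. The errors are summable over dyadic scales, which proves the proposition. ∎

By (7), $m(r)\asymp r^{-\alpha}$, and **Theorem 2(c)** follows. Lemma 3 then gives, in any domain containing $\Lambda_R$,
$$\mathbb P[\mathcal A(r,R)\mid\mathcal G_R]\le C(r/R)^\alpha.\tag{12}$$
We set $c_\circ=1/A$ and $c_*=\lambda(X_0)/A$.

## 6. Proofs of the main theorems

Return to mesh $\delta$ and the domains $\Omega_\delta$. Let $U_v$ denote either
$$\frac{X_v}{c_*\delta^\alpha}\qquad\text{or}\qquad\frac{\mathbf 1_{v\in\gamma_\delta}}{c_\circ\delta^\alpha}.$$
Define the smoothed version
$$U_v^r=k_r(\operatorname{dist}(v,\gamma_\delta)),\qquad k_r(x)=\int_1^2(sr)^{-\alpha}\mathbf 1\{x\le sr\}\,ds.$$
The function $k_r$ is bounded and continuous.

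By Proposition 13, the coefficients $\lambda$ of $U_v$ and $U_v^r$ are $A\delta^{-\alpha}$ and $A\delta^{-\alpha}(1+O((\delta/r)^c))$. Suppose the box of radius $L\ge 2r\geq 2\delta$ around $v$ lies in $\Omega_\delta$, and let $\mathcal G$ be generated by the spins outside it. For every exterior functional $\Phi$ of this box with $|\Phi|\le1$, Proposition 9 gives the **replacement estimate**
$$\big|\mathbb E[(U_v-U_v^r)\Phi\mid\mathcal G]\big|\le CL^{-\alpha}\big((r/L)^c+(\delta/r)^c\big).\tag{13}$$

### Proof of Theorem 2(a)

Use the indicator version of $U$. Fix disjoint boxes of radius $L$ around the points $v_j^\delta$. In $\mathbb E\prod_jU_{v_j^\delta}$, replace the factors by their smoothed versions one at a time.

At each replacement, the product of the other factors is an exterior functional. Each of those factors is at most $Cs^{-\alpha}$ times the indicator that a contour joins radius $2s$ to radius $L$ around its own point, where $s\in\{\delta,r\}$. The product of these bounds is $\mathcal G$-measurable. By (12), its expectation is at most $C(L,n)$. So (13) gives
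$$\lim_{r\to0}\limsup_{\delta\to0}\Big|\mathbb E\prod_jU_{v_j^\delta}-\mathbb E\prod_jU^r_{v_j^\delta}\Big|=0.$$
By (I2), the second expectation tends to $\mathbb E\prod_jk_r(\operatorname{dist}(z_j,\eta))$ as $\delta\to0$. By (I3), this tends to $G(z_1,\dots,z_n)$ as $r\to0$. ∎

The same proof applies to the other version of $U$.

### Proof of Theorem 2(b)

Let $\Phi$ be a bounded Lipschitz function of curves modulo parametrization. Define the continuous function
$$\Psi_r(z)=\mathbb E[k_r(\operatorname{dist}(z,\eta))\,\Phi(\eta)].$$

Let $v^\delta\to z$. Replacing the pieces of $\gamma_\delta$ in the $L$-box around $v^\delta$ by segments changes $\Phi$ by $O(L)$, and produces an exterior functional. By (12), (13) and (I2),
$$\limsup_{\delta\to0}\big|\mathbb E[U_{v^\delta}\Phi(\gamma_\delta)]-\Psi_r(z)\big|\le CL+CL^{-\alpha}(r/L)^c,$$
locally uniformly in $z$. Hence $\Psi_r$ converges locally uniformly to a continuous function $\Psi$, and $\mathbb E[U_{v^\delta}\Phi(\gamma_\delta)]\to\Psi(z)$.

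For $\varphi\in C_c(\Omega)$, (I3) and Zhan's decomposition (I4) give
$$\int\varphi\,\Psi\,dA=\mathbb E[\mathfrak m(\varphi)\Phi(\eta)]=\int\varphi(z)G(z)\,\mathbb E^z[\Phi]\,dA(z).$$
Both densities are continuous, so $\Psi(z)=G(z)\mathbb E^z[\Phi]$ for every $z$. Divide by the case $\Phi=1$. ∎

### Proof of Theorem 1

Take $U_v=X_v/(c_*\delta^\alpha)$. Let $\mathfrak m_\delta$ put mass $\delta^2U_v$ at each $v$; this is the rescaled counting measure of the steps. By (I2), we may couple the curves and parametrize them by $[0,1]$ so that $\gamma_\delta\to\eta$ uniformly, almost surely. Since SLE₃ is simple, we may take $\eta$ injective.

*Step 1: convergence in the interior.* Let $v,v'$ lie in a fixed compact subset of $\Omega$, and put $d=|v-v'|+\delta$. For $\delta\le s\le s'\le1$ we claim that
$$\mathbb P[\operatorname{dist}(v,\gamma_\delta)\le s,\ \operatorname{dist}(v',\gamma_\delta)\le s']\le C\,(ss'/d)^\alpha.\tag{14}$$
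If $d\le100s'$, use (12) at $v$ alone. Otherwise apply (12) to three disjoint annuli, with radii comparable to $(s,d)$, $(s',d)$ and $(d,1)$. The third is omitted when $d$ is of order one.

Fix $\varphi\in C_c(\Omega)$ and expand
$$\mathbb E\Big[\Big(\delta^2\sum_v\varphi(v)(U_v-U_v^r)\Big)^2\Big].$$
By (14), the pairs at distance at most $10L$ contribute $O(L^{2-\alpha})$. For the other pairs, $U_{v'}-U_{v'}^r$ is an exterior functional of the $L$-box around $v$. As in the proof of Theorem 2(a), these pairs contribute at most $C(L)(r^c+(\delta/r)^c)$. So the second moment tends to zero as $\delta\to0$ and then $r\to0$.

For fixed $r$, the sum $\delta^2\sum_v\varphi(v)U_v^r$ converges almost surely to $\int\varphi(z)\,k_r(\operatorname{dist}(z,\eta))\,dA(z)$. By (I3), this integral tends to $\mathfrak m(\varphi)$ as $r\to0$. Hence $\mathfrak m_\delta(\varphi)\to\mathfrak m(\varphi)$ in probability.

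*Step 2: the boundary.* By (12), $\mathbb EU_v\le C\operatorname{dist}(v,\partial\Omega_\delta)^{-\alpha}$. The boundary lengths are bounded, so the $s$-neighbourhood of $\partial\Omega_\delta$ has area $O(s)$. Its expected $\mathfrak m_\delta$-mass is therefore $O(s^{3/8})$, uniformly in $\delta$.

It follows that $\mathfrak m(\Omega)<\infty$, and that $\mathfrak m_\delta\to\mathfrak m$ weakly as finite measures on the plane, in probability. The same bound, with the one-point limit $\mathbb EU_{v^\delta}\to G(z)$, gives $\mathbb ET_\delta\to\int_\Omega G\,dA$.

*Step 3: the parametrization.* Pass to any subsequence along which $\mathfrak m_\delta\to\mathfrak m$ almost surely. Let $\Theta_\delta(t)$ be the rescaled time taken by $\gamma_\delta[0,t]$, and put $\Theta(t)=\mathfrak m(\eta[0,t])$.

Every weak subsequential limit of the measures $d\Theta_\delta$ on $[0,1]$ is pushed forward by $\eta$ to $\mathfrak m$. Since $\eta$ is injective, that limit is $d\Theta$. By (I3), $\Theta$ is continuous and strictly increasing. So $\Theta_\delta\to\Theta$ uniformly, and the inverse functions, extended by the value $1$, also converge uniformly.

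Therefore $T_\delta\to T$ and $\gamma_\delta\circ\Theta_\delta^{-1}\to\eta\circ\Theta^{-1}$ uniformly. Every sequence $\delta\to0$ has such a subsequence, so the convergence holds in probability. ∎
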